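# A short proof of the Lee–Huang–Yang upper bound with a Jastrow state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lee–Huang–Yang upper bound for the dilute Bose gas, first established by Yau and Yin, using only the pair product $\prod_{i<j}f(x_i-x_j)$ as trial function. Its square is the Boltzmann weight of a classical gas. A Poincaré inequality for this gas, applied twice, determines the pair correlation to the required precision. The proof is self-contained and covers every even repulsive potential that is integrable at infinity, hard cores included.

## 1. Introduction

### The theorem

Let $V:\mathbb R^3\to[0,\infty]$ be measurable, even, not zero almost everywhere, and integrable on $\{|x|>R\}$ for some $R>0$. On the torus $\Lambda=(\mathbb R/L\mathbb Z)^3$ consider
$$H_N=-\sum_{i=1}^N\Delta_i+\sum_{i\ne j}V_L(x_i-x_j),\qquad V_L(x)=\sum_{n\in\mathbb Z^3}V(x+nL).$$
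Each pair is counted twice, as in [YY]. Let $E(N,L)$ be the infimum of the quadratic form of $H_N$ over normalized symmetric functions in $H^1(\Lambda^N)$, with the convention $\infty\cdot0=0$.

The scattering length $a$ is defined by
$$g:=4\pi a=\min_{w\in\dot H^1}\mathcal E(1-w),\qquad \mathcal E(f)=\int_{\mathbb R^3}\big(|\nabla f|^2+Vf^2\big),$$
where $\dot H^1=\{w\in L^6:\nabla w\in L^2\}$. The minimizer $w$ is even and $0\le w\le1$. There is a positive measure $\sigma$ of total mass $g>0$ such that
$$w=\sigma*\frac1{4\pi|x|},\qquad \mathcal E(1-w+\varphi)=g+\mathcal E(\varphi)\quad\text{if }\varphi\in\dot H^1,\ \mathcal E(\varphi)<\infty. \tag{1}$$

For the smooth, rapidly decaying potentials of [YY], $1-w$ is the zero-energy scattering solution, $\sigma=V(1-w)\,dx$, and the second identity is an integration by parts. Thus $g$ is the constant $g_0$ of [YY]. The appendix proves these facts for general $V$.

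**Theorem 1.** *For every $V$ as above,*
$$\limsup_{\rho\to0}\ \limsup_{L\to\infty,\ N/L^3\to\rho}\ \frac{E(N,L)/N-g\rho}{g^{5/2}\rho^{3/2}}\le\frac{16}{15\pi^2}.$$

Equivalently, the energy per particle is at most $4\pi a\rho\big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+o(\sqrt\rho)\big)$, the value predicted by Lee, Huang and Yang [LHY].

### Previous results

Erdős, Schlein and Yau [ESY] obtained the second-order term in a weak-coupling limit. Yau and Yin [YY, Theorem 2.1] proved Theorem 1 for smooth, rapidly decaying, sufficiently small $V$. Fournais and Solovej [FS] proved the matching lower bound for a large class of radial potentials. Later upper bounds follow two routes.

* **Cubic correlations.** Basti, Cenatiempo and Schlein [BCS] simplified the proof and covered radial, compactly supported $V\in L^3$. Brooks, Oldenburg, Saint Aubin and Schlein [BOSS] reached the third order. From that work, Brooks, Oldenburg and Saint Aubin [BOS] extracted the simplest earlier proof known to us, for radial, compactly supported $V\in L^2$. These proofs combine a Weyl operator, a Bogoliubov transformation and the exponential of a cubic operator with cutoffs. They work in boxes of density-dependent size, which are then glued together.

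* **A Jastrow factor times a Bogoliubov state.** Basti, Brooks, Cenatiempo, Olgiati and Schlein treated hard spheres [BBCOS1], and then all even, compactly supported $V\ge0$ [BBCOS2]. They multiply a Bogoliubov state by a short-range pair product, and control the errors through moment bounds on local numbers of particles and excitations.

The pair product alone [J] was known to give a second term of the correct order, but not the correct constant [BCGOPS]. The cluster expansion used there requires the range of $1-f$ to be small compared with the healing length $(\rho a)^{-1/2}$. The sharp constant requires it to be large. This obstacle is discussed in the introduction of [BBCOS1].

### What is new

We show that the pair product alone gives the sharp constant. The proof uses no Bogoliubov transformation, cubic operator, gluing of boxes or cluster expansion, and it does not invoke equivalence of ensembles. It also removes the assumptions of compact support or rapid decay. Like the theorem of [YY], and unlike the later upper bounds above, Theorem 1 gives no power-law bound on the remainder.

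The idea is as follows. In the classical gas with weight $\prod f^2$, let $\lambda_x$ be the weight for inserting a particle at $x$. The quantum energy depends only on the mean and covariance of $\lambda$ (Lemma 4). A Poincaré inequality (Lemma 2) shows that $\lambda$ is nearly an affine function of the particle density, and this determines the covariance (Lemma 3). The inequality needs only a *lower* bound on the Fourier transform of $1-f^2$, so a long range does no harm.

Two ingredients are adapted from the literature and reproved here.

* Lemma 2 uses the Bochner method for birth-and-death dynamics [KL, BCDP]. Kondratiev, Kuna and Ohlerich [KKO] observed that positive definiteness can replace smallness in this method.
* Lemma 4 rests on a form of the Jackson–Feenberg identity [JF].

The grand-canonical pair product and its insertion identity also appear in [BBCOS1]. Formal optimization of pair products is classical in physics; see [CF].

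**Notation.** We write $\hat h(p)=\int e^{-ip\cdot x}h(x)\,dx$, on $\Lambda$ or on $\mathbb R^3$. Sums over $p$ run over $(2\pi/L)\mathbb Z^3$. We fix a smooth radial $\tau:\mathbb R^3\to[0,1]$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$, and put $\tau_\ell(x)=\tau(x/\ell)$.

## 2. The classical gas

Fix $z>0$ and an even Borel function $f:\Lambda\to[0,1]$. Put
$$m=1-f^2,\qquad \Psi_n=\prod_{1\le i<j\le n}f(x_i-x_j).$$
Let $X$ be the random finite configuration of points in $\Lambda$ with law
$$\mathbb E\,G=\frac1\Xi\sum_{n\ge0}\frac{z^n}{n!}\int_{\Lambda^n}G(\{x_1,\dots,x_n\})\,\Psi_n^2,$$
where $\Xi$ is the normalization. This law is translation invariant, and the number of points $|X|$ has all moments. Define
$$\lambda_x(X)=z\prod_{y\in X}f(x-y)^2,\qquad D_yG(X)=G(X\cup y)-G(X).$$
Then
$$0\le\lambda_x\le z,\qquad D_y\lambda_x=-m(x-y)\lambda_x. \tag{2}$$
Since $\lambda_x\Psi_n^2=z\Psi_{n+1}(x,\cdot)^2$, shifting $n$ by one gives the Georgii–Nguyen–Zessin identity
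$$\mathbb E\sum_{x\in X}G_x(X\setminus x)=\int_\Lambda\mathbb E[\lambda_xG_x]\,dx \tag{3}$$
for nonnegative or integrable $G$. In particular, the density is
$$\rho_z:=L^{-3}\,\mathbb E|X|=\mathbb E\lambda_x\le z.$$

For the rest of this section we assume
$$z\,\hat m(p)\ge-\tfrac12\quad\text{for all }p. \tag{4}$$

**Lemma 2 (Poincaré inequality).** *If $G$ is real and bounded by a polynomial in $|X|$, then*
$$\operatorname{Var}G\le2z\int_\Lambda\mathbb E\,(D_xG)^2\,dx.$$

*Proof.* It suffices to prove this for the law conditioned on $|X|\le n$ and then let $n\to\infty$. Within this proof, $\mathbb E$ refers to the conditioned law and $\lambda_x$ stands for $\lambda_x\mathbf 1_{|X|<n}$.

Identity (3) still holds. So does (2), with $m(x-y)$ replaced by the kernel $b=b_X(x,y)$ that equals $m(x-y)$ if $|X|\le n-2$ and equals $1$ otherwise. In both cases $0\le b\le1$ and, by (4),
$$\iint b\,\varphi(x)\varphi(y)\,dx\,dy\ge-\frac1{2z}\int\varphi^2\qquad\text{for real }\varphi\in L^2(\Lambda). \tag{5}$$

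For bounded $G$ define
$$\mathcal AG(X)=\sum_{x\in X}D_xG(X\setminus x)-\int\lambda_xD_xG\,dx.$$
By (3),
$$\mathbb E[F\,\mathcal AG]=\mathbb E\int\lambda_x\,D_xF\,D_xG\,dx. \tag{6}$$
Using $(D_xG)^2\le2G(X\cup x)^2+2G(X)^2$ and (3) again, we get $\mathbb E[G\mathcal AG]\le2(n+zL^3)\,\mathbb EG^2$. Hence $\mathcal A$ extends to a bounded nonnegative self-adjoint operator on the $L^2$ space of the law.

If $\mathcal AG=0$, then (6) and (3) show that almost surely $G(X)=G(X\setminus x)$ for all $x\in X$. By induction on $|X|$, $G=G(\emptyset)$ almost surely. So the kernel of $\mathcal A$ consists of the constants.

The definition of $\mathcal A$ and the relation $\lambda_x(X\cup y)=(1-b)\lambda_x(X)$ give
$$D_y\mathcal AG=D_yG+\sum_{x\in X}D_xD_yG(X\setminus x)-\int(1-b)\lambda_xD_xD_yG\,dx+\int b\,\lambda_xD_xG\,dx.$$
Multiply by $\lambda_yD_yG$, integrate over $y$ and take expectations. By (3), the sum over $x\in X$ contributes
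$$\mathbb E\iint(1-b)\lambda_x\lambda_y\,(D_yG+D_xD_yG)\,D_xD_yG\,dx\,dy.$$
Together with (6), this yields
$$\mathbb E(\mathcal AG)^2=\mathbb E[G\mathcal AG]+\mathbb E\iint(1-b)\lambda_x\lambda_y(D_xD_yG)^2+\mathbb E\iint b\,(\lambda_xD_xG)(\lambda_yD_yG).$$
The middle term is nonnegative. By (5) and $\lambda_x\le z$, the last term is at least $-\frac12\mathbb E[G\mathcal AG]$. Therefore $\mathcal A^2\ge\frac12\mathcal A$, and the spectrum of $\mathcal A$ lies in $\{0\}\cup[\frac12,\infty)$. It follows that $\operatorname{Var}G\le2\,\mathbb E[G\mathcal AG]$. Now use (6) and $\lambda_x\le z$. ∎

For complex random variables, write $\operatorname{Cov}(A,B)=\operatorname{Re}\mathbb E[\overline{(A-\mathbb EA)}(B-\mathbb EB)]$ and $\operatorname{Var}A=\operatorname{Cov}(A,A)$. Put
$$\tilde\lambda_p=L^{-3}\int_\Lambda e^{-ip\cdot x}\lambda_x\,dx,\qquad c_p=\operatorname{Var}\tilde\lambda_p.$$
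Translation invariance gives
$$Y(x-y):=\mathbb E[\lambda_x\lambda_y]=\rho_z^2+\sum_pc_p\,e^{ip\cdot(x-y)}. \tag{7}$$

The next lemma is the key step. It is a rigorous form of the Debye–Hückel approximation.

**Lemma 3 (screening).** *With $\kappa=2z\|m\|_2^2$,*
$$\sum_p\left|c_p-\frac1{L^3}\,\frac{\rho_z^3\,\hat m(p)^2}{1+\rho_z\hat m(p)}\right|\le z^2\big(3\kappa^{3/2}+2\kappa^2\big).$$

*Proof.* Let
$$\xi_x=\lambda_x+\rho_z\sum_{y\in X}m(x-y).$$
By (2), $D_y\xi_x=-m(x-y)(\lambda_x-\rho_z)$. Applying Lemma 2 first to $\lambda_x$ and then to $\xi_x$ gives
$$\operatorname{Var}\lambda_x\le\kappa z^2,\qquad \operatorname{Var}\xi_x\le\kappa\operatorname{Var}\lambda_x\le\kappa^2z^2.$$
Define $\tilde\xi_p$ in the same way as $\tilde\lambda_p$. By Parseval's identity,
$$\sum_pc_p\le\kappa z^2,\qquad\sum_p\operatorname{Var}\tilde\xi_p\le\kappa^2z^2. \tag{8}$$

Fix $p$, and put $t=\rho_z\hat m(p)\ge-\frac12$ and $\mu=L^{-3}\sum_{y\in X}e^{-ip\cdot y}$. Identity (3) with $G_x(X)=L^{-3}e^{ip\cdot x}\big(\mu(X\cup x)-\mathbb E\mu\big)$ gives
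$$\operatorname{Var}\mu=\operatorname{Cov}(\tilde\lambda_p,\mu)+\rho_zL^{-3}.$$
Multiply by $t^2$, substitute $t\mu=\tilde\xi_p-\tilde\lambda_p$ and rearrange:
$$c_p-\frac1{L^3}\frac{\rho_zt^2}{1+t}=\frac{2+t}{1+t}\operatorname{Cov}(\tilde\lambda_p,\tilde\xi_p)-\frac1{1+t}\operatorname{Var}\tilde\xi_p.$$
The two fractions on the right lie in $[0,3]$ and $[0,2]$, respectively. Take absolute values, sum over $p$, and use Cauchy–Schwarz and (8). ∎

## 3. The energy of the pair product

**Lemma 4.** *Suppose that $f\in H^1(\Lambda)$, and that $W=|\nabla f|^2+V_Lf^2$ satisfies $\int_\Lambda W\le\gamma<\infty$. Then*
$$L^{-3}\,\mathbb E\big[E(|X|,L)\big]\le\gamma\rho_z^2+\sum_p\Big(\gamma-\tfrac14p^2\hat m(p)\Big)c_p.$$

*Proof.* Use the variational principle for each $n$, and single out one particle by symmetry:
$$\mathbb E\big[E(|X|,L)\big]\le\frac1\Xi\sum_n\frac{z^n}{n!}\langle\Psi_n,H_n\Psi_n\rangle=\int_\Lambda\mathbb E\Big[|\nabla_x\sqrt{\lambda_x}|^2+\lambda_x\sum_{y\in X}V_L(x-y)\Big]dx.$$
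Apply the product rule to $\sqrt{\lambda_x}=\sqrt z\prod_yf(x-y)$ and use $f\nabla f=-\frac12\nabla m$. The expression in square brackets equals
$$\sum_{y\in X}\Big(W(x-y)\,\lambda_x(X\setminus y)-\tfrac14\nabla m(x-y)\cdot\nabla_x\lambda_x(X\setminus y)\Big),$$
where the second term collects the cross terms of the square.

We have $|\nabla_x\lambda_x|\le z\sum_{y\in X}|\nabla m(x-y)|$ and $\nabla m\in L^2$. Hence all terms are integrable and $Y\in H^1(\Lambda)$. Applying (3) to the sum over $y$ gives
$$L^{-3}\,\mathbb E\big[E(|X|,L)\big]\le\int_\Lambda WY-\frac14\int_\Lambda\nabla m\cdot\nabla Y.$$
By (7), $0\le Y\le\rho_z^2+\sum_pc_p$ and $\int\nabla m\cdot\nabla Y=\sum_pp^2\hat m(p)c_p$. Since $W\ge0$, the lemma follows. ∎

## 4. The pair function

Fix $\delta\in(0,1]$, which will tend to zero last, and set
$$s(k)=\sqrt{1+\frac{4g}{k^2+\delta}}-1,\qquad k\in\mathbb R^3.$$
From now on, $C$ may depend on $V$ and $\delta$, but not on $\rho$ or $L$.

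Let $\langle\cdot\rangle$ denote the average over $\theta\in[0,\pi/2]$ with probability density $\frac4\pi\cos^2\theta$. Then
$$s(k)=2g\Big\langle\frac1{k^2+\delta+4g\sin^2\theta}\Big\rangle. \tag{9}$$
To check this, put $q=k^2+\delta$, write $4g\cos^2\theta=(q+4g)-(q+4g\sin^2\theta)$, and use
$$\int_0^{\pi/2}\frac{d\theta}{q+4g\sin^2\theta}=\frac{\pi}{2\sqrt{q(q+4g)}}.$$

We obtain $f$ by replacing the Coulomb kernel in (1) with the corresponding average of Yukawa kernels.

**Lemma 5.** *For each $\rho\in(0,1]$ there is an even $f:\mathbb R^3\to[0,1]$, with $1-f\in H^1$ compactly supported, such that $m=1-f^2$ and $s_\rho(k):=\rho\,\hat m(\sqrt\rho\,k)$ satisfy:*

(a) $\displaystyle\mathcal E(f)\le g+\sqrt\rho\int k^2\Big(\frac g{k^2}-\frac s2\Big)^2\frac{dk}{(2\pi)^3}+C\rho$;

(b) $\|m\|_2^2\le C\rho^{-1/2}$, *and $s_\rho\to s$ uniformly as $\rho\to0$;*

(c) $|s_\rho(k)|\le C/(1+k^2)$.

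*Proof.* Put $\omega=\sqrt{\rho(\delta+4g\sin^2\theta)}$ and
$$K(x)=\frac{\langle e^{-\omega|x|}\rangle}{4\pi|x|},\qquad v=\sigma*K\ge0,\qquad u=w-v=\sigma*\frac{\langle1-e^{-\omega|x|}\rangle}{4\pi|x|}.$$
By (9),
$$\hat K(p)=\big\langle(p^2+\omega^2)^{-1}\big\rangle=\frac{s(p/\sqrt\rho)}{2g\rho}. \tag{10}$$
Since $\omega\ge\sqrt{\delta\rho}$, we have $v,\nabla v\in L^1$ and $\|v\|_2^2\le g^2\|K\|_2^2\le C\rho^{-1/2}$. The distribution $-\Delta K$ is a Dirac mass minus a probability density. Thus $\|\Delta v\|_1\le2g$ and $\|\Delta u\|_1=g$, where $\|\cdot\|_1$ also denotes the total variation of a measure.

The function $r\mapsto(1-e^{-\omega r})/r=\int_0^\omega e^{-tr}dt$ takes values in $[0,\omega]$, and its derivative is bounded by $\omega^2/2$. Hence
$$0\le u\le C\sqrt\rho,\qquad|\nabla u|\le C\rho. \tag{11}$$
By Plancherel's theorem, $|\hat\sigma|\le g$ and (10),
$$\|\nabla u\|_2^2\le g^2\int p^2\Big(\frac1{p^2}-\hat K\Big)^2\frac{dp}{(2\pi)^3}=\sqrt\rho\int k^2\Big(\frac g{k^2}-\frac s2\Big)^2\frac{dk}{(2\pi)^3}<\infty. \tag{12}$$

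Let $h=v+\tau_Ru$. The second term ensures that $1-h$ agrees with $1-w$ where $V$ may fail to be integrable. We have $0\le h\le w\le1$, $h\in H^1\cap W^{1,1}$ and $\|\Delta h\|_1\le C$. Since $1-h=1-w+(1-\tau_R)u$, (1) and (11) give
$$\mathcal E(1-h)=g+\mathcal E\big((1-\tau_R)u\big)\le g+\|\nabla u\|_2^2+C\rho. \tag{13}$$

Now set $f=1-\tau_\ell h$. As $\ell\to\infty$ at fixed $\rho$, we have $\tau_\ell h\to h$ in $L^1$ and in $H^1$. Also $\mathcal E(f)\to\mathcal E(1-h)$ by dominated convergence, and $\|\Delta f\|_1\le\|\Delta h\|_1+o(1)$ by the product rule. By (12) and (13), a sufficiently large $\ell=\ell(\rho)$ therefore gives (a), together with
$$\|1-f-v\|_1\le C,\qquad\|1-f\|_2^2\le C\rho^{-1/2},\qquad\|\Delta f\|_1\le C.$$

Since $m=2(1-f)-(1-f)^2$, both $\|m\|_2^2$ and $\|m-2v\|_1$ are at most $C\rho^{-1/2}$. By (10),
$$s_\rho(k)=s(k)\,\hat\sigma(\sqrt\rho\,k)/g+O(\sqrt\rho)\quad\text{uniformly in }k.$$
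Here $\hat\sigma$ is bounded and continuous, $\hat\sigma(0)=g$, and $s$ is bounded and vanishes at infinity. This proves (b) and shows that $|s_\rho|\le C$.

Finally, for $p=\sqrt\rho\,k$,
$$k^2|s_\rho(k)|=p^2|\hat m(p)|\le2\|\Delta f\|_1+2\|\nabla f\|_2^2\le C.$$
For smooth $f$ the first inequality follows from $\Delta m=-2f\Delta f-2|\nabla f|^2$. In general it follows by mollifying $f$. This proves (c). ∎

## 5. Proof of Theorem 1

Take $f$ from Lemma 5. By (c), there is $A=A(V,\delta)$ such that $\rho\|m\|_1=s_\rho(0)\le A$. Put $M=4e^{2A}$. Since $s\ge0$, part (b) shows that, for small $\rho$, condition (4) holds for all $z\le M\rho$.

Fix such a $\rho$ and let $L\to\infty$ with $N/L^3\to\rho$. For large $L$, the support of $1-f$ lies in $(-L/2,L/2)^3$, and we regard $f$ as a function on $\Lambda$. This does not change $\hat m(p)$. The periodic extension of $f$ is pointwise at most $f$, so Lemma 4 applies with $\gamma=\mathcal E(f)$.

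**Step 1: the particle number.** For $t\in[0,1]$ we have $0\le e^{-t}-(1-t)\le t^2$. Telescoping gives
$$\prod_j(1-t_j)\ge e^{-\sum_jt_j}-\sum_jt_j^2\qquad\text{for }t_j\in[0,1].$$
Apply this to $\lambda_0/z=\prod_{y\in X}(1-m(y))$ and use Jensen's inequality:
$$\rho_z\ge z\big(e^{-\rho_z\|m\|_1}-\rho_z\|m\|_2^2\big).$$
If $\rho_z\le2\rho$ held at $z=M\rho$, the right side would be at least $\rho(4-C\sqrt\rho)$. This is a contradiction for small $\rho$, so $\rho_{M\rho}>2\rho$.

Since $\rho_z$ is continuous in $z$ and $\rho_z\le z$, for large $L$ we can choose $z\le M\rho$ such that
$$\mathbb E|X|=N+N^{2/3}.$$
Then $\rho_z\to\rho$ as $L\to\infty$. Lemma 2 gives $\operatorname{Var}|X|\le2zL^3=O(N)$, so $\mathbb P(|X|\ge N)\to1$ by Chebyshev's inequality.

The energy $E(n,L)$ is nonnegative. It is also nondecreasing in $n$, as one sees by freezing one particle and dropping the nonnegative terms that involve it. Thus
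$$\mathbb P(|X|\ge N)\,E(N,L)\le\mathbb E\big[E(|X|,L)\big]. \tag{14}$$

**Step 2: the limit $L\to\infty$.** Combine (14) with Lemmas 4 and 3. By Lemma 5, the factor $\mathcal E(f)-\frac14p^2\hat m(p)$ is bounded in absolute value by $C$, and $\kappa\le C\sqrt\rho$. The error from Lemma 3 is therefore at most $C\rho^{11/4}$.

The main term is a Riemann sum. Its summand is continuous in $p$ and $\rho_z$, and is $O((1+|p|)^{-4})$ uniformly in $L$. Let $e(\rho)=\limsup E(N,L)/L^3$. Substituting $p=\sqrt\rho\,k$, we obtain
$$e(\rho)\le\mathcal E(f)\rho^2+\rho^{5/2}\int\Big(\mathcal E(f)-\frac{k^2s_\rho}4\Big)\frac{s_\rho^2}{1+s_\rho}\,\frac{dk}{(2\pi)^3}+C\rho^{11/4}.$$

**Step 3: the limit $\rho\to0$.** We have $s_\rho\ge-\frac12$ and $g\le\mathcal E(f)\le g+C\sqrt\rho$. Lemma 5 and dominated convergence give
$$\limsup_{\rho\to0}\frac{e(\rho)-g\rho^2}{\rho^{5/2}}\le\int\left[k^2\Big(\frac g{k^2}-\frac s2\Big)^2+\Big(g-\frac{k^2s}4\Big)\frac{s^2}{1+s}\right]\frac{dk}{(2\pi)^3}. \tag{15}$$

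**Step 4: the limit $\delta\to0$.** The left side of (15) does not depend on $\delta$. By (9),
$$\frac{2g}{k^2+1+4g}\le s(k)\le\frac{2g}{k^2}.$$
So the integrand in (15) is bounded by a $\delta$-independent multiple of $k^{-2}(1+k^2)^{-1}$, and we may set $\delta=0$. Then $4g=k^2s(s+2)$, and the integrand becomes
$$\frac{g^2}{k^2}+\frac{k^2s^2/4-gs}{1+s}=\frac{g^2}{k^2}-\frac{k^2s^2}4=\frac{g^2}{k^2}-g-\frac{k^2}2+\frac{|k|}2\sqrt{k^2+4g}.$$
Multiplied by $r^2$, where $r=|k|$, this has the primitive
$$F(r)=g^2r-\frac{gr^3}3-\frac{r^5}{10}+\frac{(r^2+4g)^{5/2}}{10}-\frac{2g(r^2+4g)^{3/2}}3.$$
We have $F(\infty)=0$ and $F(0)=-\frac{32}{15}g^{5/2}$. Hence the right side of (15) tends to
$$\frac1{2\pi^2}\cdot\frac{32}{15}\,g^{5/2}=\frac{16}{15\pi^2}\,g^{5/2}.$$
Since $\limsup E(N,L)/N=e(\rho)/\rho$, Theorem 1 follows. ∎

**Remark (Dirichlet boundary conditions).** The same bound holds in a Dirichlet box, by a standard argument also used in [YY]. Choose a real $\chi\in C_c^\infty((-1,L+1)^3)$ with $\sum_{n\in\mathbb Z^3}\chi(x+nL)^2=1$ and $\|\nabla\chi\|_2^2\le CL^2$. For a normalized periodic $\Psi$ and $t\in\Lambda$, the function
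$$\Psi(x_1+t,\dots,x_N+t)\prod_i\chi(x_i)$$
is normalized. Its potential energy is no larger than that of $\Psi$, because $V\le V_L$. Its kinetic energy, averaged over $t$, exceeds that of $\Psi$ by $NL^{-3}\|\nabla\chi\|_2^2$. Thus the Dirichlet energy in a box of side $L+2$ is at most $E(N,L)+CN/L$.

## Appendix. The scattering solution for general potentials

This appendix is not needed for the potentials of [YY]. For compactly supported $V$, compare [BBCOS2, Lemma 2.1].

*The minimizer.* The infimum defining $g$ is finite, since $\mathcal E(1-\tau_R)<\infty$. A minimizing sequence has a subsequence that converges weakly in $\dot H^1$ and almost everywhere. By weak lower semicontinuity and Fatou's lemma, its limit $w$ is a minimizer. It is unique by strict convexity, and hence even. Truncation to $[0,1]$ does not increase the energy, so $0\le w\le1$. If $g=0$, then $w=0$ and $V=0$ almost everywhere, which is excluded.

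Put $f_0=1-w$. The first variation gives
$$\int\big(\nabla f_0\cdot\nabla\varphi+Vf_0\varphi\big)=0\qquad\text{if }\varphi\in\dot H^1,\ \mathcal E(\varphi)<\infty. \tag{16}$$
This proves the second identity in (1).

*Positivity of $\sigma$.* For $0\le\varphi\in C_c^\infty$ and $t>0$, the competitor $(f_0-t\varphi)_+$ has no more potential energy than $f_0$. Hence $\|\nabla f_0\|_2\le\|\nabla(f_0-t\varphi)\|_2$. Letting $t\to0$ shows that $\sigma:=\Delta f_0=-\Delta w$ is a positive distribution, and therefore a measure.

*The mass of $\sigma$.* Taking $\varphi=\tau_\ell f_0$ in (16) gives
$$\int\tau_\ell\,d\sigma=\int\tau_\ell\big(|\nabla f_0|^2+Vf_0^2\big)+\int w\,\nabla w\cdot\nabla\tau_\ell.$$
The last term is bounded by $\|w\|_6\|\nabla\tau\|_3\|\nabla w\|_{L^2(|x|>\ell)}$, which tends to zero as $\ell\to\infty$. So $\sigma$ has mass $g$.

Finally, $w-\sigma*(4\pi|x|)^{-1}$ is harmonic and lies in $L^1+L^6$. It therefore vanishes, by the mean value property. This proves (1).
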